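\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Frac}{Frac}

\title[Ivrii's conjecture for linear images]{Ivrii's conjecture for all but
countably many linear images of every smooth domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any bounded smooth domain of any dimension $d\ge2$, the
periodic billiard trajectories have measure zero for all but countably many
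Euclidean metrics up to scale. Weyl's two-term law therefore holds for all
but countably many linear images of the domain, up to similarity. For
cylindrical mirrors, including hard balls of any positive masses in any
smooth container, no metric is exceptional. For algebraic mirrors the
possible exceptions are explicit. The same results hold for Plakhov's
invisibility conjecture. The proof uses the constancy of the length, descent
of a square root, and orders of vanishing along the isotropic cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Consider light rays in $\R^d$, $d\ge2$, and a \emph{mirror system} $\Gamma$,
that is, a finite or countable family of embedded $C^\infty$ hypersurfaces.
These mirrors need not be closed or disjoint. A \emph{Euclidean metric} is a
positive definite symmetric matrix $g$, and we write $g(v,w)=v\cdot gw$.
At a point of a mirror with tangent hyperplane $\{w:n\cdot w=0\}$, the
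reflection for this metric is
\begin{equation}\label{eq:reflection}
 Rw=w-2\,\frac{n\cdot w}{n\cdot g^{-1}n}\,g^{-1}n.
\end{equation}
It is an involution, it preserves $g$, and $n\cdot Rw=-n\cdot w$.

A \emph{ray with $k\ge1$ reflections} consists of points $x_1,\ldots,x_k$,
each on a specified mirror, and $g$-unit vectors $v_0,\ldots,v_k$ such that
\begin{equation}\label{eq:ray}
 \begin{aligned}
 n_i\cdot v_{i-1}&\ne0, & v_i&=R_iv_{i-1} &&(1\le i\le k),\\
 x_{i+1}-x_i&=r_iv_i, & r_i&>0 &&(1\le i<k).
 \end{aligned}
\end{equation}
Here $n_i$ and $R_i$ are the data of \eqref{eq:reflection} at $x_i$.
Let $\ell_0$ be the oriented line through $x_1$ with direction $v_0$, and for
$i\ge1$ let $\ell_i$ be the oriented line through $x_i$ with direction $v_i$.
The ray \emph{returns} if $\ell_k=\ell_0$. In that case put $x_{k+1}=x_1$ and
define $r_k\in\R$ by $x_1-x_k=r_kv_k$. Pairing the relation
$\sum_{i=1}^kr_iv_i=0$ with $v_0=v_k$ shows that the \emph{length} of the ray
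satisfies
\begin{equation}\label{eq:positive}
 L=\sum_{i=1}^kr_i=\sum_{i=1}^{k-1}r_i\bigl(1-g(v_i,v_0)\bigr)>0.
\end{equation}
The inequality is strict because $v_1\ne v_0$.
We call $g$ \emph{exceptional} for $\Gamma$ if the lines $\ell_0$ of the
returning rays do not form a null set in the manifold of oriented lines.
This property is unchanged when $g$ is multiplied by a positive number.

Two conjectures concern returning rays. The first is Ivrii's
conjecture~\cite{Ivr80}: in a bounded domain $\Omega\subset\R^d$ with
$C^\infty$ boundary, the periodic billiard trajectories have measure zero.
As usual, we consider only trajectories whose reflections are transversal,
occur at smooth boundary points, and do not accumulate in finite time. In a
smooth domain the others form a null set \cite[Sec.~1.3]{SV97}.
Let $N(\tau)$ count the Dirichlet or Neumann eigenvalues of $\Omega$ below
$\tau^2$, and let $\omega_d$ be the volume of the unit ball in $\R^d$.
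Ivrii \cite{Ivr80} proved that if the periodic trajectories in such a domain
have measure zero, then
\begin{equation}\label{eq:weyl}
 N(\tau)=\frac{\omega_d|\Omega|}{(2\pi)^d}\,\tau^d
 \mp\frac{\omega_{d-1}|\partial\Omega|}{4(2\pi)^{d-1}}\,\tau^{d-1}
 +o(\tau^{d-1}),
\end{equation}
with the minus sign in the Dirichlet case. Formula \eqref{eq:weyl} is Weyl's
conjecture; see \cite[Conj.~7.2 and Open Problem~6]{Kre26}.
The second is Plakhov's invisibility conjecture \cite[Conj.~8.2]{Pla12}.
A line is \emph{invisible} for a reflecting body if light arriving along it
hits the body and, after finitely many reflections, leaves along the same
oriented line. The conjecture says that these lines form a null set whenever
the boundary is piecewise $C^\infty$.

For period three, Ivrii's conjecture is due to Rychlik in the
plane~\cite{Ryc89} and to Vorobets in every dimension~\cite{Vor94}.
Glutsyuk and Kudryashov settled period four in the plane~\cite{GK12}.
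For all periods at once, it holds for polygons, for convex analytic domains
\cite{Vas84,SV97}, and for a residual set of domains in the $C^\infty$
topology~\cite{PS88}. The last result uses arbitrary local perturbations of
the boundary. Glutsyuk proved both Ivrii's and Plakhov's conjectures for an
odd number of reflections in plane algebraic mirrors that avoid the two
isotropic points at infinity \cite[Cor.~1.10 and Cor.~1.21]{Glu14}.
Weinreich treated all periods for the generic plane algebraic curve of each
degree~\cite{Wei24}. On the round sphere the analogous statement is false
\cite{BKNZ12,Gon26}.
We keep an arbitrary smooth mirror system fixed, in any dimension, and allow
any number of reflections.

\begin{theorem}[Main theorem]
\label{thm:main}
Every mirror system in $\R^d$, $d\ge2$, has at most countably many
exceptional Euclidean metrics, up to positive factors.
\end{theorem}

For two kinds of mirrors the metric can be prescribed. A mirror is
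\emph{cylindrical} if a fixed vector $b\ne0$ is tangent to it everywhere;
its cross-section is an arbitrary smooth hypersurface. A mirror is
\emph{noncircular algebraic} for $g$ if it lies in the zero set of a nonzero
real polynomial $P$ whose homogeneous part of highest degree is not divisible
by $g(x,x)$. In the plane this is Glutsyuk's condition.

\begin{theorem}[A prescribed metric]
\label{thm:fixed}
Let $g$ be a Euclidean metric on $\R^d$, $d\ge2$. If each mirror of $\Gamma$
is cylindrical or noncircular algebraic for $g$, then $g$ is not exceptional
for $\Gamma$.
\end{theorem}

In particular, mirrors contained in an algebraic hypersurface of degree $m$
have at most $m/2$ exceptional metrics up to scale. In the next statement,
lengths in the physical space are measured with the standard metric.

\begin{corollary}[Periodic and invisible trajectories]
\label{cor:applications}
\leavevmode
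\begin{enumerate}
\item[(a)] Let $\Omega\subset\R^d$ be a bounded domain with piecewise
$C^\infty$ boundary. For all $A\in GL_d(\R)$ outside countably many cosets
$\R_{>0}\,O(d)A_0$, the periodic trajectories in $A\Omega$ and the lines
invisible for $A\Omega$ have measure zero. If $\partial\Omega$ is $C^\infty$,
then \eqref{eq:weyl} holds for these domains $A\Omega$.
\item[(b)] The same conclusions hold for $\Omega$ itself if each piece of
its boundary is cylindrical or noncircular algebraic.
\item[(c)] Let two or more balls of any fixed positive masses move with
elastic collisions, their centers being confined to bounded domains with
piecewise $C^\infty$ boundaries. Then the periodic motions have measure zero
on every positive energy level.
\end{enumerate}
\end{corollary}

For example, if any smooth bounded domain is stretched in one direction by
a factor $s>0$, then Weyl's conjecture holds for all but countably many $s$.
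The full conjectures assert that there are no exceptions. We do not prove
this, and Theorem~\ref{thm:main} does not locate the possible exceptions.

The strategy comes from the proof by Liu and Liu that five positive masses
have finitely many Dziobek central configurations \cite{LL26}. On a
hypothetical continuum of such configurations, a sum of radicals is constant
because it is a critical value. They use positivity to show that the radicals
descend to the function field of the continuum \cite[Lem.~2.1]{LL26}, and
then reach a contradiction from the orders of zeros and poles.
Here the critical value is $L$. Let $\xi_0$ be the direction of $\ell_0$,
scaled to have last coordinate one, and put $\sigma_0=g(\xi_0,\xi_0)$. Then
\[
 L=\Lambda\sqrt{\sigma_0},
\]
where $\Lambda$ lies in the field $K$ generated over the constants by the
line $\ell_0$, the reflection points, and the jets of the mirrors at those
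points. On a set of returning rays of positive measure, $L$ is a constant in
a sense made precise below. By \eqref{eq:positive} it is nonzero, so
$\sigma_0$ is a square in $K$.

We contradict this by constructing an order function on $K$ for which
$\sigma_0$ has a simple zero. Geometrically, the ray degenerates to the
complex isotropic cone $g(\xi,\xi)=0$. Such a degeneration was used by
Glutsyuk for plane algebraic mirrors \cite[Prop.~3.1]{Glu14}. His
contradiction comes from the alternation of the two isotropic directions and
requires an odd period. A smooth mirror cannot be continued to complex
points, so we extend the order function algebraically, one reflection at a
time. If the metric varies while a line stays fixed, then the next reflection
point and all the jets there stay fixed, whereas the isotropic cone moves.
This prevents these quantities from having zeros or poles along the cone.

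Subsection~\ref{sec:setup} constructs the field and proves the descent.
Subsection~\ref{sec:orders} contains three lemmas on orders, and
Subsection~\ref{sec:reflections} applies them at a reflection point.
The theorems and the corollary are deduced in Subsection~\ref{sec:completion}.

\section{Proof of the main theorem}
\label{sec:proof}

We prove Theorems~\ref{thm:main} and~\ref{thm:fixed} together, and call them
the \emph{variable case} and the \emph{fixed case}. Assume throughout that
the theorem under consideration fails for $\Gamma$. Normalize all metrics by
$g(e,e)=1$, where $e\ne0$ is a fixed rational vector.

\subsection{Algebraic reduction and the constant length}
\label{sec:setup}

Fix a sequence of $k$ mirrors, and consider the rays reflected by them in
this order, for all normalized metrics. By the transversality in
\eqref{eq:ray} and the implicit function theorem, these rays form a second
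countable manifold with local coordinates $(g,\ell_0)$. Near any ray, a
rational linear change of coordinates in $\R^d$ makes the last coordinate of
every $v_j$ nonzero and represents each mirror near $x_i$ as the graph of a
smooth function $f_i$ of the first $d-1$ coordinates. Write
\[
 \begin{gathered}
 \ell_j=(a_j,0)+\R\xi_j,\qquad \xi_j=(u_j,1),\qquad
 z_j=(a_j,u_j)\in\R^{2d-2},\qquad \sigma_j=g(\xi_j,\xi_j),\\
 x_i=(t_i,\rho_i),\qquad \rho_i=f_i(t_i),\qquad
 f_{i,\alpha}=(\partial^\alpha f_i)(t_i),\qquad n_i=(-\nabla f_i(t_i),1).
 \end{gathered}
\]
Let $\lambda_i\ne0$ be the last coordinate of $R_i\xi_{i-1}$. Then
\begin{equation}\label{eq:step}
 t_i=a_{i-1}+\rho_iu_{i-1}=a_i+\rho_iu_i,\qquad
 R_i\xi_{i-1}=\lambda_i\xi_i,\qquad
 \sigma_{i-1}=\lambda_i^2\sigma_i.
\end{equation}
All rays, for all sequences of mirrors, are covered by countably many such
charts $G\times B$. Here $G$ is an open set of normalized metrics and
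$B\subset\R^{2d-2}$ is a bounded open set of values of $z_0$.

In the variable case put $\Bbbk=\Q$. In the fixed case let $\Bbbk\subset\R$
be the countable field generated by the coordinates of the vectors $b$ and
the coefficients of the polynomials $P$ attached to the mirrors.
Given a point of a chart, let $S_i$ be the countable set of real numbers
consisting of the coordinates of $t_i$ and all the $f_{i,\alpha}$, including
$f_{i,0}=\rho_i$. Define
\[
 F=\Bbbk\bigl(g,z_0,\ldots,z_k,S_1,\ldots,S_k,\sqrt{\sigma_0}\bigr)\subset\R.
\]
Vectors and matrices are adjoined, differentiated, and said to lie in a ring
entry by entry. A derivation $D:F\to F$ vanishing on $\Bbbk$ is
\emph{tangent} if it obeys the chain rule on every mirror:
\begin{equation}\label{eq:tangent}
 Df_{i,\alpha}=\sum_{p=1}^{d-1}f_{i,\alpha+\epsilon_p}\,Dt_{i,p}
 \qquad\text{for all }i,\alpha,
\end{equation}
where $\epsilon_p$ is the $p$th unit multi-index. Tangent derivations form an
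$F$-vector space. This space is closed under commutators, because
$f_{i,\alpha+\epsilon_p+\epsilon_q}$ is symmetric in $p,q$. Put
\[
 \cD=\{D\text{ tangent}:Dg=0\},\qquad
 C=\{y\in F:Dy=0\text{ for all }D\in\cD\}.
\]
We call $C$ the field of \emph{constants}. It contains $\Bbbk$ and $g$.

For $\alpha=0$, equation \eqref{eq:tangent} says that $n_i\cdot Dx_i=0$.
Differentiating $x_i=(a_j,0)+\rho_i\xi_j$, where $j\in\{i-1,i\}$, therefore
gives
\begin{equation}\label{eq:vertex}
 Dx_i=w-\frac{n_i\cdot w}{n_i\cdot\xi_j}\,\xi_j,
 \qquad w=(Da_j+\rho_iDu_j,0),
\end{equation}
for every tangent derivation $D$. In particular, by \eqref{eq:tangent},
\begin{equation}\label{eq:kills}
 Da_j+\rho_iDu_j=0\quad\Longrightarrow\quad D\text{ vanishes on }S_i.
\end{equation}
These two statements do not require $Dg=0$.

The first part of the next lemma rests on a familiar fact: the derivatives
of a smooth function vanish almost everywhere on its zero set. It is used
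for periodic trajectories in \cite[Sec.~1.3]{SV97} and \cite{GK12}.

\begin{lemma}[Derivations at a returning ray]
\label{lem:derivations}
There is a returning ray for which the following statements hold.
\begin{enumerate}
\item[(i)] For each $j$, the map $D\mapsto Dz_j$ is an isomorphism
$\cD\to F^{2d-2}$.
\item[(ii)] In the variable case, there are a symmetric matrix $h$ over $C$,
not a scalar multiple of $g$, and tangent derivations $T_0,\ldots,T_k$ with
\[
 T_jz_j=0,\qquad T_jg=h,\qquad T_jC\subset C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, let $B_g\subset B$ be the relatively closed set of $z_0$ for
which the ray $(g,z_0)$ returns. There are countably many charts. Hence in
one of them $B_g$ has positive measure for the prescribed $g$ in the fixed
case, and for uncountably many $g$ in the variable case.
The listed generators of $F$ are values of smooth functions on $G\times B$.
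Let $\mathcal R$ be the countable $\Bbbk$-algebra generated by these functions.

In the variable case we first choose $g$. For $\phi\in\mathcal R$, let
$\chi_{\phi,g}$ be the indicator function of $\{z\in B:\phi(g,z)=0\}$.
The map
\[
 g\longmapsto\bigl(g,(\chi_{\phi,g})_{\phi\in\mathcal R}\bigr)
 \in G\times L^1(B)^{\mathcal R}
\]
is injective, and its target is separable and metrizable. An uncountable
subset of such a space contains a nonisolated point. We can therefore find
$g$ with $|B_g|>0$ and metrics $g_\nu\ne g$ such that $g_\nu\to g$ and
$\chi_{\phi,g_\nu}\to\chi_{\phi,g}$ in $L^1(B)$ for every $\phi$.
After passing to a subsequence, $(g_\nu-g)/\|g_\nu-g\|$ converges to a matrix
$h_0\ne0$. For each $\phi$, a further subsequence of the indicator functions
converges almost everywhere. Thus, for almost every $z$ with $\phi(g,z)=0$,
we have $\phi(g_\nu,z)=0$ for infinitely many $\nu$. At such a point the
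derivative of $\phi$ in the direction $h_0$ is zero.

In both cases, the set where $\phi(g,\cdot)$ vanishes and its gradient does
not is a smooth hypersurface of $B$, hence a null set. Since $\mathcal R$ is
countable, we can choose $z_0\in B_g$ with the following property. Whenever
$\phi\in\mathcal R$ vanishes at $(g,z_0)$, so do its first partial derivatives
with respect to $z_0$ and, in the variable case, its derivative in the
direction $h_0$. We take the ray $(g,z_0)$.

Each of these derivatives of $\phi$ at $(g,z_0)$ now depends only on the
number $\phi(g,z_0)$. By the quotient rule it defines a derivation $F\to\R$,
which vanishes on $\Bbbk$ and satisfies \eqref{eq:tangent}. Its composition
with any $F$-linear map $\pi:\R\to F$ is a tangent derivation.
Choosing $\pi(1)=1$ and using the partial derivatives shows that
$D\mapsto Dz_0$ maps $\cD$ onto $F^{2d-2}$.

Suppose that $D\in\cD$ and $Dz_j=0$ for some $j$. By \eqref{eq:kills}, $D$
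vanishes on the sets $S_i$ with $i\in\{j,j+1\}$, $1\le i\le k$. By
\eqref{eq:step} it then vanishes on the coordinates of the adjacent lines.
Continuing in both directions gives $D=0$. So all the maps in (i) are
injective. The one with $j=0$ is surjective, so $\dim_F\cD=2d-2$, and (i)
follows.

For (ii), use the derivative in the direction $h_0$ and choose $\pi$ with
$\pi(h_0)\ne0$. This gives a tangent derivation with $Dg\ne0$. Among all such
derivations choose $D$ so that $h=Dg$ has the fewest nonzero entries, and
scale it so that one entry is $1$. For $Y\in\cD$, the matrix $Yh=[Y,D]g$ has
fewer nonzero entries than $h$, so it is zero. Thus $h$ lies in $C$.
The normalization gives $h(e,e)=0$, so $h$ is not a multiple of $g$.
By (i), subtracting an element of $\cD$ from $D$ gives $T_j$ with $T_jz_j=0$.
Finally, $[Y,T_j]g=Yh=0$ for $Y\in\cD$, so $[Y,T_j]\in\cD$. For $c\in C$
this yields $YT_jc=[Y,T_j]c=0$, that is, $T_jc\in C$.
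\end{proof}

We fix this ray for the rest of the proof. By (i), there is for each $j$ a
basis $\partial/\partial a_{j,p}$, $\partial/\partial u_{j,p}$ of $\cD$ dual
to the coordinates of $z_j$. Let $\cB_j$ be this basis in the fixed case,
and this basis together with $T_j$ in the variable case. Put
\[
 K=C(z_0,S_1,\ldots,S_k)\subset F.
\]
By \eqref{eq:step}, the field $K$ contains all $z_j$ and all $\lambda_i$.

\begin{lemma}[The constant length and descent]
\label{lem:descent}
The length $L$ belongs to $C$, and $\sqrt{\sigma_0}$ belongs to $K$.
\end{lemma}

\begin{proof}
We have $v_0=\pm\xi_0/\sqrt{\sigma_0}$. With the same sign,
\eqref{eq:step} and $x_{i+1}-x_i=r_iv_i$ give
\begin{equation}\label{eq:sides}
 v_i=\pm\frac{\lambda_1\cdots\lambda_i}{\sqrt{\sigma_0}}\,\xi_i,\qquad
 r_i=\pm\frac{\rho_{i+1}-\rho_i}{\lambda_1\cdots\lambda_i}\sqrt{\sigma_0}
 \qquad(1\le i\le k),
\end{equation}
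where $\rho_{k+1}=\rho_1$. These quantities lie in $F$.
Let $D\in\cD$. Since $g(v_i,v_i)=1$, we have $g(v_i,Dv_i)=0$, and hence
$Dr_i=g(Dx_{i+1}-Dx_i,v_i)$. Summing and using $v_k=v_0$ gives
\[
 DL=\sum_{i=1}^kg(Dx_i,v_{i-1}-v_i).
\]
Each term is zero, because $v_{i-1}-v_i$ is a multiple of $g^{-1}n_i$ and
$n_i\cdot Dx_i=0$. Thus $L\in C$. By \eqref{eq:sides},
$L=\Lambda\sqrt{\sigma_0}$ with $\Lambda\in K$. The positivity
\eqref{eq:positive} gives $\Lambda\ne0$, so $\sqrt{\sigma_0}=L/\Lambda\in K$.
\end{proof}

\subsection{Orders along the isotropic cone}
\label{sec:orders}

For a nonzero $\sigma\in F$, a \emph{$\sigma$-ring} is a discrete valuation
ring $\cO$ with $\Q\subset\cO\subset F$ whose maximal ideal is $\sigma\cO$.
Every nonzero element of its fraction field $\Frac\cO$ is then uniquely of the
form $\sigma^m\eta$, with $m\in\mathbb Z$ and $\eta$ a unit of $\cO$.
The integer $m$ is its \emph{order}.

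For $S\subset F$, an \emph{$S$-extension} of $\cO$ is a $\sigma$-ring
$\cO'\supset\cO[S]$ in which every element has the form $y/y'$, with
$y,y'\in\cO[S]$ and $y'$ a unit of $\cO'$. The product and quotient rules
give, for every derivation $D$ of $F$,
\begin{equation}\label{eq:stable}
 D\cO\subset\cO'\ \text{ and }\ DS\subset\cO'
 \quad\Longrightarrow\quad D\cO'\subset\cO'.
\end{equation}
The next lemma is standard valuation theory. The one after it is a local
form of the classical extension of constants in differential algebra
\cite[Chap.~II, Sec.~1]{Kol73}. We include the short proofs.

\begin{lemma}[Adjoining one element]
\label{lem:one}
Let $\cO$ be a $\sigma$-ring and $y\in F$. Suppose that $y$ is transcendental
over $\Frac\cO$, or that $y$ is a root of a polynomial over $\cO$ whose
leading coefficient and discriminant are units. Then $\cO$ has a
$\{y\}$-extension.
\end{lemma}

\begin{proof}
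In the first case, localize the polynomial ring $\cO[y]$ at the prime ideal
generated by $\sigma$. In the second case $y$ is integral over the integrally
closed ring $\cO$. Its monic minimal polynomial $q$ therefore has coefficients
in $\cO$, and $\cO[y]\cong\cO[X]/(q)$. Since $q$ divides the given polynomial,
its reduction modulo $\sigma$ is squarefree. Hence $\cO[y]/(\sigma)$ is a
nonzero finite product of fields. Localizing $\cO[y]$ at a maximal ideal
containing $\sigma$ gives a Noetherian local domain whose maximal ideal is
generated by $\sigma$. Such a ring is a discrete valuation ring
\cite[Chap.~I, Prop.~2]{Ser79}.
\end{proof}

\begin{lemma}[A derivation transverse to $\sigma=0$]
\label{lem:transverse}
Let $\cO$ be a $\sigma$-ring. Let $Z$ be a derivation of $F$ such that
$Z\cO\subset\cO$ and $Z\sigma$ is a unit of $\cO$.
\begin{enumerate}
\item[(i)] Every nonzero $y\in\Frac\cO$ with $Zy=0$ is a unit of $\cO$.
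\item[(ii)] If $Z$ vanishes on a countable set $S\subset F$, then $\cO$ has
an $S$-extension.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $y=\sigma^m\eta$ with $\eta$ a unit. Then $Zy=0$ gives
$mZ\sigma=-\sigma\,Z\eta/\eta\in\sigma\cO$, which forces $m=0$.

For (ii), first take one element $y\in S$. If $y$ is transcendental over
$\Frac\cO$, Lemma~\ref{lem:one} applies. Otherwise let $q$ be its monic
minimal polynomial over $\Frac\cO$. Applying $Z$ to $q(y)=0$ gives an equation
of smaller degree, so $Z$ vanishes on all coefficients of $q$. It then also
vanishes on the discriminant of $q$, which is nonzero in characteristic zero.
By (i), the coefficients lie in $\cO$ and the discriminant is a unit.
So Lemma~\ref{lem:one} applies again.

By \eqref{eq:stable}, the resulting ring is preserved by $Z$, and $Z\sigma$
remains a unit. We may therefore adjoin the elements of $S$ successively.
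In the union of these rings $\sigma$ is not a unit, and every nonzero element
is a unit times a power of $\sigma$. This union is an $S$-extension.
\end{proof}

\begin{lemma}[Polynomials prime to $\sigma$ are units]
\label{lem:units}
Fix $j$ and write $u,\xi,\sigma$ for $u_j,\xi_j,\sigma_j$. Let $y$ be either
$u_j$ or $z_j$, and let $\cO$ be a $\sigma$-ring containing $C$ and $y$.
Suppose that derivations $Y_p\in\cD$ preserve $\cO$ and satisfy
$Y_py_q=\delta_{pq}$. Let $E$ be a field with $C\subset E\subset\Frac\cO$ on
which all $Y_p$ vanish. Then $E\subset\cO$. Moreover, $Q(y)$ is a unit of
$\cO$ for every polynomial $Q$ over $E$ that is not divisible by the
polynomial $\sigma(u)=g((u,1),(u,1))$.
\end{lemma}

\begin{proof}
We have $\partial\sigma/\partial u_p=2(g\xi)_p$ for $p<d$, and
\[
 \sigma=\sum_{p<d}u_p(g\xi)_p+(g\xi)_d.
\]
If none of these partial derivatives were a unit, every coordinate of $g\xi$
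would lie in $\sigma\cO$. As $g^{-1}$ lies in $C\subset\cO$, the same would
hold for $\xi$, whose last coordinate is $1$. So $\partial\sigma/\partial u_p$
is a unit for some $p$. Let $Z$ be the given derivation dual to this $u_p$.
Lemma~\ref{lem:transverse}(i) applies to $Z$ and gives $E\subset\cO$.

The coordinates of $y$ are algebraically independent over $E$, since the given
derivations would lower the degree of a nontrivial relation. The quadratic
polynomial $\sigma$ has no real zeros, so it is irreducible over $E\subset\R$.
It has degree two in $u_p$ and is coprime to $Q$. Eliminating $u_p$ gives
polynomials $Q_1,Q_2$ over $E$ such that
\[
 Q_0=Q_1Q+Q_2\sigma
\]
is nonzero and does not involve $u_p$. Then $Q_0(y)\ne0$ and $Z(Q_0(y))=0$,
so $Q_0(y)$ is a unit. Hence $Q(y)\notin\sigma\cO$.
\end{proof}

\subsection{Orders at a reflection point}
\label{sec:reflections}

A ring is \emph{adapted to $\ell_j$} if it is a $\sigma_j$-ring, contains $C$
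and $z_j$, and is preserved by every derivation in $\cB_j$.
For such a ring, Lemma~\ref{lem:units} applies with $y=z_j$ and $E=C$.
Put $F_i=C(S_i)$. This field contains $x_i$, $n_i$, and the matrix $R_i$.

\begin{lemma}[The next reflection point has no pole]
\label{lem:no-pole}
Let $1\le i\le k$, and let $\cO$ be adapted to $\ell_{i-1}$. There are a set
$S\subset F_i$ and an $S$-extension $\cO'$ of $\cO$ such that
\[
 \rho_i\in\cO',\qquad F_i\subset\Frac\cO'.
\]
\end{lemma}

\begin{proof}
Write $a,u,\xi,\sigma$ for the data of $\ell_{i-1}$.

\smallskip\noindent\emph{The variable case.}
The derivation $Z=T_{i-1}$ preserves $\cO$, and $Z\sigma=h(\xi,\xi)$.
This is a polynomial over $C$ of degree at most two in $u$. It is not
divisible by $\sigma$, because $h$ is not a multiple of $g$. By
Lemma~\ref{lem:units} it is a unit. Since $Z$ vanishes on $a$ and $u$, it
vanishes on $S_i$ by \eqref{eq:kills}. Now apply
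Lemma~\ref{lem:transverse}(ii) with $S=S_i$.

\smallskip\noindent\emph{The fixed case, with a cylindrical mirror at $x_i$.}
Let $b=(b',b_d)\in\Bbbk^d$ be the nonzero vector tangent to the mirror. Then
$b'\cdot\nabla f_i=b_d$ identically, and differentiation gives
\begin{equation}\label{eq:cylinder}
 \sum_{p}b_p\,f_{i,\alpha+\epsilon_p}=0\qquad(|\alpha|\ge1).
\end{equation}
Consider
\[
 Z=\sum_{p=1}^{d-1}(b_p-b_du_p)\frac{\partial}{\partial u_p}.
\]
It preserves $\cO$ and satisfies $Za=0$ and $Z\xi=b-b_d\xi$. Hence
$Z\sigma=2g(\xi,b)-2b_d\sigma$. Since $g(\xi,b)$ is a nonzero polynomial of
degree at most one in $u$, Lemma~\ref{lem:units} shows that $Z\sigma$ is a
unit. From \eqref{eq:vertex} and $n_i\cdot b=0$ we obtain $Zx_i=\rho_ib$.

Choose a nonzero $c\in\Bbbk^d$ with $c\cdot b=0$. By \eqref{eq:tangent} and
\eqref{eq:cylinder}, $Z$ vanishes on
\[
 S=\{c\cdot x_i\}\cup\{f_{i,\alpha}:|\alpha|\ge1\}.
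\]
Let $\cO'$ be an $S$-extension given by Lemma~\ref{lem:transverse}(ii).
In the identity $c\cdot x_i=c\cdot(a,0)+\rho_i\,c\cdot\xi$, the factor
$c\cdot\xi$ is a unit by Lemma~\ref{lem:units}. Thus $\rho_i\in\cO'$. Then
$t_i=a+\rho_iu$ also lies in $\cO'$, and so does all of $S_i$.

\smallskip\noindent\emph{The fixed case, with a noncircular algebraic mirror
at $x_i$.}
Removing repeated factors from $P$ preserves the hypothesis, so assume that
$P$ is squarefree. Let $P_{\rm top}$ be its homogeneous part of highest
degree. The number $\rho_i$ is a root of
\[
 q(X)=P\bigl((a,0)+X\xi\bigr)\in\cO[X].
\]
The leading coefficient $P_{\rm top}(u,1)$ is not divisible by $\sigma$, so it
is a unit. The discriminant of $q$ is a polynomial $\Delta(a,u)$ over $\Bbbk$.
We claim that $\Delta$ is not divisible by $\sigma$ either.

For this purpose regard $a,u$ as complex variables. The conditions
$\sigma(u)=0$ and $P_{\rm top}(u,1)\ne0$ define a nonempty set of lines of
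dimension $2d-3$. If $\Delta$ vanishes at such a line, the line contains a
point $x\in\mathbb C^d$ with
\begin{equation}\label{eq:bad-pairs}
 P(x)=0,\qquad\nabla P(x)\cdot(u,1)=0,\qquad
 \sigma(u)=0,\qquad P_{\rm top}(u,1)\ne0.
\end{equation}
The pair $(x,u)$ determines the line. It therefore suffices to show that
these pairs form a set of dimension at most $2d-4$.

For $d\ge3$, the quadric $\sigma=0$ is irreducible of dimension $d-2$ and lies
in no hyperplane. Pairs with $\nabla P(x)\ne0$ thus have dimension at most
$(d-1)+(d-3)$. Since $P$ is squarefree, pairs with $\nabla P(x)=0$ have
dimension at most $(d-2)+(d-2)$. For $d=2$, there are two values of $u$.
If one of them had infinitely many solutions $x$ of \eqref{eq:bad-pairs}, a
component of the curve $P=0$ would be a line with direction $(u,1)$.
This contradicts $P_{\rm top}(u,1)\ne0$ and proves the claim.

By Lemma~\ref{lem:units}, the discriminant of $q$ is a unit.
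Lemma~\ref{lem:one} gives a $\{\rho_i\}$-extension $\cO'$, and it contains
$x_i$. Since the root $\rho_i$ is simple, $\nabla P(x_i)\ne0$. This gradient
is a multiple of $n_i$, so its last coordinate is nonzero. Implicit
differentiation of $P(t,f_i(t))=0$ now shows that every $f_{i,\alpha}$ lies
in $\Bbbk(x_i)\subset\Frac\cO'$.
\end{proof}

This is the only step that needs a variable metric or a hypothesis on the
mirror, and it can fail without them. A chord of the sphere $g(x,x)=1$ that
starts at $x$ with direction $\xi$ ends at $x-2g(x,\xi)\xi/g(\xi,\xi)$, which
has a pole along the isotropic cone.

\begin{lemma}[Reflection preserves the simple zero]
\label{lem:propagation}
The ring $\cO'$ of Lemma~\ref{lem:no-pole} contains $F_i$ and is adapted
to $\ell_i$.
\end{lemma}

\begin{proof}
Consider the derivations that turn the incoming line about $x_i$:
\[
 Y_p=\frac{\partial}{\partial u_{i-1,p}}
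 -\rho_i\frac{\partial}{\partial a_{i-1,p}},\qquad 1\le p\le d-1.
\]
They belong to $\cD$ and vanish on $F_i$ by \eqref{eq:kills}. They map $\cO$
into $\cO'$, since $\rho_i\in\cO'$. By \eqref{eq:stable} they preserve $\cO'$.
Apply Lemma~\ref{lem:units} to $\cO'$, with $y=u_{i-1}$ and $E=F_i$.
We find that $F_i\subset\cO'$, and that $c\cdot\xi_{i-1}$ is a unit of $\cO'$
for every nonzero $c\in F_i^d$. Taking for $c$ the vector $n_i$ and the last
row of $R_i$ shows that
\begin{equation}\label{eq:three-units}
 n_i\cdot\xi_{i-1},\qquad\lambda_i,\qquad
 n_i\cdot\xi_i=-\lambda_i^{-1}\,n_i\cdot\xi_{i-1}
\end{equation}
are units. By \eqref{eq:step}, $z_i$ lies in $\cO'$ and $\sigma_i$ is a unit
multiple of $\sigma_{i-1}$. So $\cO'$ is a $\sigma_i$-ring.

It remains to prove that $\cB_i$ preserves $\cO'$.
Let $j\in\{i-1,i\}$ and $D\in\cB_j$. The coordinates of $Dz_j$ are $0$ or $1$,
so \eqref{eq:vertex} and \eqref{eq:three-units} show that $Dx_i$ lies in
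$\cO'$. Then $DS_i\subset\cO'$ by \eqref{eq:tangent}. Also $DC\subset C$, and
every nonzero element of $F_i$ is a unit. Hence
\begin{equation}\label{eq:jets-regular}
 DF_i\subset\cO'\qquad(D\in\cB_{i-1}\cup\cB_i).
\end{equation}
Together with \eqref{eq:stable}, this proves that $\cB_{i-1}$ preserves $\cO'$.

Now let $D\in\cB_i$. Since $R_i$ is an involution, \eqref{eq:step} gives
\[
 \lambda_i^{-1}=(R_i\xi_i)_d,\qquad
 \xi_{i-1}=\lambda_iR_i\xi_i,\qquad a_{i-1}=t_i-\rho_iu_{i-1}.
\]
Differentiating these identities in turn, and using \eqref{eq:three-units}
and \eqref{eq:jets-regular}, shows that $Dz_{i-1}$ lies in $\cO'$.
Put $D'=D$ if $D\in\cD$, and $D'=T_i-T_{i-1}$ if $D=T_i$. Then $D'\in\cD$ and
$D'z_{i-1}=Dz_{i-1}$. By Lemma~\ref{lem:derivations}(i),
\[
 D'=\sum_{p=1}^{d-1}\Bigl((Da_{i-1,p})\frac{\partial}{\partial a_{i-1,p}}
 +(Du_{i-1,p})\frac{\partial}{\partial u_{i-1,p}}\Bigr).
\]
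Thus $D$ is an $\cO'$-linear combination of elements of $\cB_{i-1}$, and it
preserves $\cO'$.
\end{proof}

\subsection{Completion of the proof}
\label{sec:completion}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed}]
Suppose that one of the theorems fails, and take the returning ray of
Lemma~\ref{lem:derivations}. As in the proof of Lemma~\ref{lem:units}, the
coordinates of $z_0$ are algebraically independent over $C$, and $\sigma_0$ is
irreducible in the polynomial ring $C[z_0]$. This ring is preserved by
$\cB_0$. Its localization $\cO_0$ at the prime ideal $(\sigma_0)$ is
therefore adapted to $\ell_0$.

Lemmas~\ref{lem:no-pole} and~\ref{lem:propagation} give successively rings
\[
 \cO_0\subset\cO_1\subset\cdots\subset\cO_k
\]
such that $\cO_i$ is adapted to $\ell_i$ and contains $F_i$ for $i\ge1$.
At each step a generator of the maximal ideal remains a generator. Hence
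$\sigma_0$ has order one in $\cO_k$, and $K\subset\Frac\cO_k$.
By Lemma~\ref{lem:descent}, $\sigma_0$ is a square in $K$, so its order is
even. This contradiction proves both theorems.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
Let $\Gamma$ consist of the smooth pieces of $\partial\Omega$. An invisible
line is the line $\ell_0$ of a returning ray. So is the line carrying any
segment of a periodic trajectory. The map sending a point and a unit vector
to their oriented line is a submersion, so preimages of null sets are null.
Both sets in question are therefore null for every nonexceptional metric.

The map $A$ carries the rays of $\Gamma$ for the metric $A^TA$ to the rays of
$A\Gamma$ for the standard metric. Two matrices give proportional metrics
exactly when they lie in the same coset $\R_{>0}\,O(d)A_0$. Thus
Theorem~\ref{thm:main} gives (a), and Theorem~\ref{thm:fixed} gives (b).
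In both cases \eqref{eq:weyl} follows from Ivrii's theorem, as stated in the
Introduction.

For (c), let $q_1,\ldots,q_M$ be the centers and $m_1,\ldots,m_M$ the masses,
where $M\ge2$. The motion is a billiard in the configuration space, with the
metric $\sum_im_i|dq_i|^2$. A wall constraining $q_i$ is tangent to the
translations of any other center. A hypersurface $|q_i-q_j|=\mathrm{const}$
is tangent to the simultaneous translations of all centers. So every mirror
is cylindrical, and Theorem~\ref{thm:fixed} applies for every choice of
positive masses.
\end{proof}

\end{document}
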